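\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pr}{\mathfrak{p}}
\newcommand{\tors}{\mathrm{tors}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Conductors and $3$-torsion over fields with large torsion]{Conductors and $3$-torsion over number fields with many torsion points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G05, 11R29; Secondary 14G05, 11G15.}
\keywords{Class groups, elliptic curves, integral points, descent.}

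\begin{abstract}
For every $\epsilon>0$ we exhibit a number field $F$ with the following property. Over any number field containing $F$, there are $O(N^{\epsilon})$ elliptic curves with a given conductor of norm $N$, and a quadratic extension whose discriminant has norm $D$ has $O(D^{1/4+\epsilon})$ ideal classes of order $3$. The results are unconditional. They rest on a number field analogue of the Ogg--Shafarevich rank bound for the curves $y^2=x^3+k$, in which the size of a torsion group replaces the size of the constant field. We also obtain uniform bounds for rational points on twists.
\end{abstract}
\maketitle

\section{Introduction}
Helfgott and Venkatesh \cite{HV} reduced two counting problems to the problem of bounding the rank of $E_k: y^2=x^3+k$. One concerns elliptic curves of given conductor, and the other concerns $3$-torsion in quadratic class groups. We show that one finite extension of the ground field, chosen independently of $k$, makes the rank at most an arbitrarily small multiple of the logarithm of the conductor, up to a constant. The exponents in the two problems then tend to $0$ and to $1/4$.

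\subsection{Conductors and class groups}
Let $K$ be a number field containing a primitive cube root of unity $\omega$. Define
\begin{equation}\label{eq:q}
q(K)=\max_{k\in K^*}\#E_k(K)_{\tors},\qquad \theta(K)=\frac{2\beta}{\log q(K)},
\end{equation}
where $\beta=0.2782\dots$ is the sphere-packing constant called $\beta(0)$ in \cite{HV}. We prove that the number of elliptic curves over $K$ of conductor $\mathfrak{N}$ is
\begin{equation}\label{eq:A}
O_{K,\epsilon}\bigl((N\mathfrak{N})^{\theta(K)+\epsilon}\bigr)
\end{equation}
(Theorem \ref{thm:conductor}). We also prove that every quadratic extension $L/K$, with discriminant of absolute norm $D$, satisfies
\begin{equation}\label{eq:B}
\#\Cl(L)[3]\ll_{K,\epsilon} D^{\frac14+\frac54\theta(K)+\epsilon}
\end{equation}
(Theorem \ref{thm:class}). The same bound holds for the number of cubic extensions of $K$ with a given discriminant of norm $D$ (Cor.\ \ref{cor:cubic}).

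The quantity $\theta(K)$ can be made as small as we please. Let $F_n=\Q(\omega,E_1[n])$; this is an abelian extension of $\Q(\omega)$. If $K\supset F_n$ and $n\ge2$, then $q(K)\geq n^2$, and so the exponents in (\ref{eq:A}) and (\ref{eq:B}) may be taken to be
\[
\frac{0.279}{\log n}\qquad\text{and}\qquad \frac14+\frac{0.348}{\log n}.
\]
Here $\mathfrak{N}$ ranges over all ideals of $K$, and $L$ over all quadratic extensions of $K$; nothing is assumed to come from a subfield. In this normalization the trivial exponent is $1/2$ in both problems, for every $K$.

The limiting values $0$ and $1/4$ are the ones obtained over $\Q$ by Brumer and Silverman \cite{BS} and by Wong \cite{Wo}, respectively, assuming the Birch--Swinnerton-Dyer conjecture and the generalized Riemann hypothesis. To our knowledge they had not been approached unconditionally over any number fields.

These results fall short of the conjectures, which predict the exponent $\epsilon$ in both problems over every fixed field. Our field depends on $\epsilon$, the exponent in (\ref{eq:B}) does not go below $1/4$, and we obtain nothing new over $\Q$ itself.

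\subsection{Ranks of twists}
Write $M$ for the product of the norms of the primes of bad reduction of $E_k$. Over $\mathbb{F}_q(t)$, with $q$ prime to $6$, the Ogg--Shafarevich formula gives $\rank E_k\leq 2\log M/\log q$ (see \cite{Sh}). Thus a quantity that is exponential in the rank is at most a small power of $M$ when $q$ is large. The proof passes to the algebraic closure of the constant field, a step with no counterpart for number fields. Nevertheless we show (Theorem \ref{thm:rank}) that
\begin{equation}\label{eq:C}
\rank E_k(K)\leq (2+\epsilon)\frac{\log M}{\log q(K)}+O_{K,\epsilon}(1).
\end{equation}
A constant curve over $\mathbb{F}_q(t)$ has about $q$ rational torsion points, so even the constant $2$ is the same.

The idea is simple. A descent by $n$ bounds $n^{\rank}$, rather than $2^{\rank}$ or $3^{\rank}$, in terms of the class number of the $n$-division field. Over $\Q$ a large $n$ is of no use, since the degree of that field grows like a power of $n$, and so does the exponent of $M$ in its discriminant. However, nearly all of the division field is common to all the curves $E_k$. Once the common part has been put into the ground field, what is left is an extension of degree at most $6$, whatever the value of $n$. Its class number is at most a power of $M$ that does not depend on $n$, and we gain a factor of $\log n$.

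In \cite{HV}, the rank is bounded by the $3$-torsion of a class group and the $3$-torsion by the rank, and the final exponent is a fixed point. The bound (\ref{eq:C}) uses only the size of a class number, and so it removes this circularity.

The same argument bounds rational points. In \S\ref{sec:rational} we show that each plane cubic $E_k$ has $O_K(B^{240/\log q(K)})$ rational points of height at most $B$, uniformly in $k$, and we treat the twists of a curve of higher genus.

\subsection{Relation to other work}
Over $\Q$, the exponents in \cite{HV} are $0.22377\dots$ for conductors and $0.44178\dots$ for $3$-torsion. Pierce \cite{Pi} independently obtained an exponent below $1/2$ for the latter. Ellenberg and Venkatesh \cite{EV2} reached $1/3$, and Chan and Koymans \cite{CK} reached $0.3194$. Inserted in the argument of \cite[Thm.\ 4.5]{HV}, the last bound gives the exponent $0.1618$ for conductors. For comparison, all of $E_1[6]$ is rational over $\Q(\omega,\sqrt[3]{2})$, so (\ref{eq:A}) holds with exponent $0.1553$ over every number field containing this sextic field. For a general ground field, \cite{HV} indicates a bound $D^{1/2-\rho_K}$ for cubic extensions, with some $\rho_K>0$.

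Bounding ranks by class groups of division fields is classical; see, e.g., \cite{OT}. Shankar and Tsimerman \cite{ST} estimate the Selmer group of a finite Galois module by realizing that module inside a convenient torus or elliptic curve. They pass from class groups to elliptic curves, and we pass in the opposite direction. Our Lemma \ref{lem:classpart} is in substance a case of the upper bound in the Brauer--Siegel theorem for tori \cite{Ts}; we give a direct proof. The reductions in \S\ref{sec:appl} are number field versions of those in \cite{BS} and \cite{HV}. What we add to these ingredients is the choice of ground field, and the resulting bound (\ref{eq:C}).

A proof of Vojta's conjecture has recently been announced \cite{OAI}, and has been applied in \cite{JOP} to count elliptic curves of bounded conductor. We make no use of it.

\section{Notation and preliminaries}
\subsection{Number fields and their places}
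For a number field $K$ we write $\OO_K$, $\Delta_K$, $\Cl(K)$, $R_K$ and $G_K$ for its ring of integers, the absolute value of its discriminant, its class group, its regulator and its absolute Galois group. The absolute norm of an ideal $\mathfrak{a}$ is $N\mathfrak{a}$. The absolute logarithmic height is $h$, and $h_K=[K:\Q]h$. Unless we say otherwise, implied constants may depend on the ground field $K$ and on $\epsilon$.

Throughout, $S$ is a finite set of places of $K$ containing the infinite ones, and $\OO_{K,S}$ is the ring of $S$-integers. Let $M(S)$ be the product of $N\pr$ over the finite places $\pr\in S$. Only finitely many primes have norm below a given bound. Hence, for every fixed $C\geq 1$,
\begin{equation}\label{eq:divisor}
C^{\#S}\ll_{C} M(S)^{\epsilon}.
\end{equation}
We fix a set $S_0$, containing the infinite places and the primes dividing $6$, such that $\OO_{K,S_0}$ is a principal ideal domain. Adjoining a fixed set of places to $S$ changes $M(S)$ by a bounded factor.

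Let $L/K$ have degree $m$ and be unramified outside $S$. A tamely ramified prime divides the relative discriminant to a power at most $m-1$, and the wild primes contribute $O_m(1)$. Together with Landau's bound $\#\Cl(L)\ll_m\Delta_L^{1/2+\epsilon}$, this gives
\begin{equation}\label{eq:landau}
\Delta_L\ll_m M(S)^{m-1},\qquad \#\Cl(L)\ll_m M(S)^{(m-1)/2+\epsilon}.
\end{equation}

For a finite $G_K$-module $W$, let $H^1(K,W;S)$ be the group of classes in $H^1(G_K,W)$ that are unramified outside $S$.

\subsection{Elliptic curves}
Except in Lemma \ref{lem:cohom} and \S\ref{subs:genus}, we assume that $\omega\in K$. Put $\OO=\Z[\omega]$; its group of units is $\mu_6$. The automorphisms
\[
[\zeta](x,y)=(\zeta^2x,\zeta^3y),\qquad \zeta\in\mu_6,
\]
extend to an action of $\OO$ on $E_k$ defined over $K$. By $\rank E_k(K)$ we mean the rank over $\Z$, which is twice the rank over $\OO$. The torsion subgroup of $E_k(\overline K)$ is isomorphic to $\Q(\omega)/\OO$ as an $\OO$-module. Its finite submodules are therefore the groups $E_k[\nu]\cong\OO/\nu$, for non-zero $\nu\in\OO$.

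We abbreviate $q(K)$ and $\theta(K)$ to $q$ and $\theta$. The maximum in (\ref{eq:q}) is finite by \cite{Me}. It is at least $12$, because $E_1[2]$ and the points $(0,\pm1)$ of order $3$ are rational over $\Q(\omega)$.

Let $\hat h$ be the canonical height, normalized as in \cite{HV}, and let $\hat h_K=[K:\Q]\hat h$. Since $E_k$ is isomorphic to $E_1$ over $\overline K$,
\begin{equation}\label{eq:height}
\hat h(P)=\tfrac16\,h\bigl(x(P)^3/k\bigr)+O(1)
\end{equation}
for all $P\neq 0$, with an absolute implied constant. We write $E_k(K,S)$ for the set of solutions of $y^2=x^3+k$ in $\OO_{K,S}$.

We shall need two results on such solutions.

\begin{prop}[Helfgott--Venkatesh]\label{prop:HV}
Let $k\in\OO_K$ be non-zero, and let $S$ contain the primes dividing $6k$. Put $s=\#S$ and $r=\rank E_k(K)$. For $h_0\geq1$ and sufficiently small $\epsilon>0$, the number of $P\in E_k(K,S)$ with $\hat h(P)\leq h_0$ is
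\[
\ll C^s\epsilon^{-2(s+[K:\Q])}s^{[K:\Q]}(1+\log h_0)^2e^{(\beta+\epsilon)r},
\]
where $C$ is an absolute constant.
\end{prop}
\begin{proof}
This is \cite[Thm.\ 3.8]{HV} with $t=0$.
\end{proof}

\begin{prop}[B\'erczes--Evertse--Gy\H{o}ry]\label{prop:BEG}
There is a constant $c=c(K)$ such that, for all non-zero $k\in\OO_{K,S}$ and all $(x,y)\in E_k(K,S)$,
\[
h(x)\leq (2s)^{cs}M(S)^ce^{c\,h(k)},\qquad s=\#S.
\]
\end{prop}
\begin{proof}
This is a weakened form of \cite[Thm.\ 2.2]{BEG}, applied to $X^3+k$.
\end{proof}

\section{Ranks and integral points}
\subsection{Class groups of cyclic extensions}
The first lemma is standard. We need to know on what the constant depends.

\begin{lem}\label{lem:cohom}
Let $L/K$ be a Galois extension of number fields with group $\Gamma$, unramified outside $S$. Let $W$ be a finite $\Gamma$-module. Then
\[
\#H^1(K,W;S)\leq C^{\#S}\,\#\Hom_\Gamma(\Cl(L),W),
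\]
where $C$ depends only on $\#W$ and $[L:\Q]$.
\end{lem}
\begin{proof}
The kernel of restriction to $G_L$ lies in $H^1(\Gamma,W)$, which has bounded order. The image consists of $\Gamma$-equivariant homomorphisms $G_L^{\mathrm{ab}}\to W$ that are unramified outside $S$.

There are at most $[L:K]\#S$ places $w$ of $L$ above $S$. For each of them, every finite quotient of $L_w^*$ is generated by $[L:\Q]+2$ elements. By local class field theory, a homomorphism thus has boundedly many possible restrictions to the decomposition group at $w$. The homomorphisms for which all these restrictions vanish are unramified everywhere, and so factor through $\Cl(L)$.
\end{proof}

Given a character $\chi:G_K\to\mu_6$, let $(\OO/\nu)(\chi)$ denote $\OO/\nu$ with $G_K$ acting through $\chi$. The bound (\ref{eq:landau}) would give the next lemma with exponent $5/2$. That is already enough for the statement in the abstract. To obtain the constant in (\ref{eq:C}), we discard the classes that come from subfields.

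\begin{lem}\label{lem:classpart}
Let $\chi:G_K\to\mu_6$ be unramified outside $S$. Let $L$ be the fixed field of its kernel, and let $\Gamma=\Gal(L/K)$. Then, for every non-zero $\nu\in\OO$,
\[
\#\Hom_\Gamma\bigl(\Cl(L),(\OO/\nu)(\chi)\bigr)\ll M(S)^{1+\epsilon}.
\]
\end{lem}
\begin{proof}
Regard $\OO$ as a $\Z[\Gamma]$-algebra by means of $\chi$, and put $X=\Cl(L)\otimes_{\Z[\Gamma]}\OO$. The group in question is $\Hom_{\OO}(X,\OO/\nu)$. Since $X$ is a direct sum of cyclic $\OO$-modules, this group has order at most $\#X$.

If $[L:K]\leq2$, then $\#X\leq(\#\Cl(L))^2$. If $[L:K]=3$, then $\Z[\Gamma]\to\OO$ is onto, and $\#X\leq\#\Cl(L)$. In both cases (\ref{eq:landau}) gives the result.

Suppose, then, that $\Gamma=\langle\sigma\rangle$ has order $6$. Let $L_2$ and $L_3$ be the intermediate fields of degrees $2$ and $3$ over $K$.

{\em Classes from subfields.} Define
\[
B_2=(1+\sigma^2+\sigma^4)\Cl(L),\qquad B_3=(1+\sigma^3)\Cl(L).
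\]
The map $\Z[\Gamma]\to\OO$ is onto and kills $1+\sigma^2+\sigma^4$ and $1+\sigma^3$. Hence $X$ is a quotient of $\Cl(L)/(B_2+B_3)$.

The group $B_i$ is the image of the composite
\[
\Cl(L)\to\Cl(L_i)\to\Cl(L)
\]
of the norm and the extension of ideals. By class field theory, the cokernel of the first map has order at most $[L:L_i]$. The kernel of the second embeds in $H^1(\Gal(L/L_i),\OO_L^*)$, a group that is killed by $6$ and has boundedly many generators. Thus $\#B_i\gg\#\Cl(L_i)$.

The intersection $B_2\cap B_3$ is fixed by $\sigma^2$ and $\sigma^3$, and hence by $\Gamma$. Chevalley's formula for the number of invariant classes \cite[Ch.\ 13, Lem.\ 4.1]{La} gives $\#\Cl(L)^\Gamma\leq 6^{\#S}\#\Cl(K)$. Therefore
\begin{equation}\label{eq:X}
\#X\ll 6^{\#S}\,\frac{\#\Cl(L)}{\#\Cl(L_2)\,\#\Cl(L_3)}.
\end{equation}

{\em The class number formula.} Let $\mathfrak f$ be the conductor of $\chi$. Since $\chi$ is tame away from $6$, we have $N\mathfrak f\ll M(S)$. Moreover
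\[
\frac{\zeta_L(s)\zeta_K(s)}{\zeta_{L_2}(s)\zeta_{L_3}(s)}=L(s,\chi)L(s,\overline\chi),\qquad
\frac{\Delta_L\Delta_K}{\Delta_{L_2}\Delta_{L_3}}=(\Delta_K\, N\mathfrak f)^2 .
\]
Let $s\to1$ and use the standard estimate $L(1,\chi)\ll (N\mathfrak f)^\epsilon$. The four fields contain boundedly many roots of unity, so we obtain
\begin{equation}\label{eq:acnf}
\frac{\#\Cl(L)}{\#\Cl(L_2)\,\#\Cl(L_3)}\cdot\frac{R_L}{R_{L_2}R_{L_3}}\ll N\mathfrak f\cdot|L(1,\chi)|^2\ll M(S)^{1+\epsilon}.
\end{equation}

{\em Regulators.} It remains to show that $R_L\gg R_{L_2}R_{L_3}$. Let $U$ be the image of $\OO_L^*$ under the logarithmic embedding. The space $V=U\otimes\R$ has bounded dimension, and $\Gamma$ acts on it by isometries. It is the orthogonal sum of the spaces $V_e=\ker\Phi_e(\sigma)$, $e\mid6$, where $\Phi_e$ is the $e$th cyclotomic polynomial.

Six times the projection onto $V_e$ is given by an element of $\Z[\Gamma]$. Hence $U_e=U\cap V_e$ is a lattice in $V_e$, and
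\[
6U\subset\bigoplus_{e\mid 6}U_e\subset U.
\]
If $c_e$ is the covolume of $U_e$, it follows that $R_L\asymp c_1c_2c_3c_6$.

For $i=2,3$, the subgroup of $U$ fixed by $\Gal(L/L_i)$ is $U\cap(V_1\oplus V_i)$. It contains the image of $\OO_{L_i}^*$, and taking norms shows that the quotient is killed by $[L:L_i]$. So $R_{L_i}\asymp c_1c_i$. In the same way $c_1\asymp R_K\asymp 1$.

By Northcott's theorem, the non-zero vectors of $U$ have length bounded below in terms of $[L:\Q]$. Minkowski's theorem then gives $c_6\gg1$. We conclude that $R_L\gg R_{L_2}R_{L_3}$. The lemma now follows from (\ref{eq:X}), (\ref{eq:acnf}) and (\ref{eq:divisor}).
\end{proof}

\subsection{A descent of large degree}
\begin{thm}\label{thm:rank}
Let $K$ be a number field containing $\omega$, and let $q=q(K)$. Then, for every $S$ and every $k\in\OO_{K,S}^*$,
\[
q^{\frac12\rank E_k(K)}\ll_{K,\epsilon}M(S)^{1+\epsilon}.
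\]
\end{thm}
\begin{proof}
Fix $k_0\in K^*$ with $\#E_{k_0}(K)_{\tors}=q$. This torsion group is an $\OO$-module, so it equals $E_{k_0}[\nu]$ for some $\nu\in\OO$ of norm $q$. After adjoining a fixed set of primes to $S$, we may assume that $6$, $q$ and $k_0$ are $S$-units.

Choose $u\in\overline K$ with $u^6=k/k_0$. The character $\chi(\sigma)=\sigma(u)/u$ takes values in $\mu_6$ and is unramified outside $S$. The map $\phi(x,y)=(u^2x,u^3y)$ is an $\OO$-linear isomorphism $E_{k_0}\to E_k$ over $\overline K$, and
\[
\sigma(\phi(P))=[\chi(\sigma)]\,\phi(\sigma P)\qquad(\sigma\in G_K).
\]
Since $G_K$ acts trivially on $E_{k_0}[\nu]$, it follows that
\[
E_k[\nu]\cong(\OO/\nu)(\chi).
\]

The curve $E_k$ has good reduction outside $S$, and the degree $q$ of $\nu$ is an $S$-unit. The Kummer map of the isogeny $\nu$ therefore embeds $E_k(K)/\nu E_k(K)$ in $H^1(K,E_k[\nu];S)$; see \cite[Ch.\ X, \S4]{Si1}. By Lemmas \ref{lem:cohom} and \ref{lem:classpart},
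\[
q^{\frac12\rank E_k(K)}\leq\#\bigl(E_k(K)/\nu E_k(K)\bigr)\ll C^{\#S}M(S)^{1+\epsilon},
\]
where $C$ depends only on $K$. Apply (\ref{eq:divisor}).
\end{proof}

For an arbitrary $k\in K^*$, let $M(k)$ be the product of $N\pr$ over the primes $\pr\nmid6$ with $6\nmid v_\pr(k)$. These are the primes of bad reduction of $E_k$ that do not divide $6$. Let $S$ consist of these primes and of $S_0$. Then $k$ is an $S$-unit times a sixth power, and so
\begin{equation}\label{eq:rankM}
\rank E_k(K)\leq(2+\epsilon)\frac{\log M(k)}{\log q}+O(1).
\end{equation}
This proves (\ref{eq:C}).

\begin{Rem}
The constant $C$ grows with $q$ and with $[K:\Q]$. This does no harm, because it is raised only to the power $\#S=o(\log M(S))$. The class number is the one term that is as large as a power of $M(S)$, and its exponent does not depend on $q$ or $K$.
\end{Rem}

\subsection{Bounding integral points}
\begin{cor}\label{cor:points}
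For every $S$ and every $k\in\OO_{K,S}^*$,
\[
\#E_k(K,S)\ll_{K,\epsilon}M(S)^{\theta+\epsilon}.
\]
In particular, for non-zero $k\in\OO_K$, the equation $y^2=x^3+k$ has $O(|N_{K/\Q}k|^{\theta+\epsilon})$ solutions in $\OO_K$.
\end{cor}
\begin{proof}
We may assume that $S\supset S_0$. Each $\pr\in S\setminus S_0$ becomes principal when multiplied by one of finitely many integral ideals supported on $S_0$. By Dirichlet's unit theorem, the product has a generator $\pi_\pr$ with $h(\pi_\pr)\ll\log N\pr$. The elements $\pi_\pr$, together with $\OO_{K,S_0}^*$, generate $\OO_{K,S}^*$.

Multiplying $k$ by the sixth power of an $S$-unit does not change $\#E_k(K,S)$. We may therefore assume that $k\in\OO_K$ and $h(k)\ll\log M(S)$.

Since $\#S\ll\log M(S)$, Prop.\ \ref{prop:BEG} and (\ref{eq:height}) show that all $P\in E_k(K,S)$ satisfy $\hat h(P)\leq h_0$, for some $h_0\geq 1$ with $\log h_0\ll(\log M(S))^2$. By Prop.\ \ref{prop:HV} and (\ref{eq:divisor}),
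\[
\#E_k(K,S)\ll M(S)^\epsilon e^{(\beta+\epsilon)r}=M(S)^\epsilon\,\bigl(q^{r/2}\bigr)^{2(\beta+\epsilon)/\log q},
\]
where $r=\rank E_k(K)$. The statement follows from Theorem \ref{thm:rank}, as $\epsilon$ is arbitrary.
\end{proof}

\section{Elliptic curves and $3$-torsion}\label{sec:appl}
We now attach integral points on the curves $E_k$ to ideal classes of order $3$ and to elliptic curves. The first construction uses about $D^{1/4}$ values of $k$. The second uses only $O(M(S)^\epsilon)$ values.

\subsection{Bounds for $3$-torsion and cubic extensions}
\begin{thm}\label{thm:class}
Let $K$ be a number field containing $\omega$. Let $L/K$ be a quadratic extension whose relative discriminant has norm $D$. Then
\[
\#\Cl(L)[3]\ll_{K,\epsilon}D^{\lambda+\epsilon},\qquad \lambda=\frac14+\frac54\theta(K).
\]
Numerically, $\lambda=\frac14+\frac{0.695\dots}{\log q(K)}$.
\end{thm}
\begin{proof}
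Let $n=[K:\Q]$. In this proof, $|\cdot|_v$ is the usual complex absolute value at an infinite place $v$.

Write $L=K(\sqrt d)$ and $(d)=\mathfrak s\mathfrak t^2$, with $\mathfrak s$ integral and square-free. Multiplying $d$ by a square, we may assume that $\mathfrak t$ lies in a fixed set of integral representatives for $\Cl(K)$. Then $d\in\OO_K$ and $|N_{K/\Q}d|\asymp N\mathfrak s\asymp D$. Multiplying further by the square of a unit, we may assume that
\begin{equation}\label{eq:d}
|d|_v\asymp D^{1/n}\qquad\text{for all }v\mid\infty.
\end{equation}
If $y+z\sqrt d\in\OO_L$ with $y,z\in K$, then $2y$ and $4z^2d$ are integral, and hence so is $2z\mathfrak t$. There is thus a positive integer $m$, depending only on $K$, such that $m\OO_L\subset\OO_K[\sqrt d]$.

Let $\mathfrak b$ represent a class in $\Cl(L)[3]$, and let $\mathfrak b^3=(b)$. To control the units of $L$ we use a skew box, as in \cite{B+}. The region
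\[
\bigl\{\xi\in L\otimes\R:\ |\xi|_w\leq c\,D^{1/(4n)}|b|_w^{-1/3}\text{ for all }w\mid\infty\bigr\}
\]
has volume $\asymp c^{2n}D^{1/2}/N\mathfrak b$. The lattice $\mathfrak b^{-1}$ has covolume $\asymp D^{1/2}/N\mathfrak b$. For a suitable $c=c(K)$, Minkowski's theorem provides a non-zero $\xi\in\mathfrak b^{-1}$ in the region.

Put $\mathfrak a=m\xi\mathfrak b$ and $\alpha=m^3\xi^3b$. Then $\mathfrak a$ lies in the given class, $(\alpha)=\mathfrak a^3$, and $|\alpha|_w\ll D^{3/(4n)}$ for all $w\mid\infty$. We can write $\alpha=y+z\sqrt d$ with $y,z\in\OO_K$. By (\ref{eq:d}),
\begin{equation}\label{eq:z}
|z|_v\ll D^{1/(4n)}\qquad\text{for all }v\mid\infty.
\end{equation}
The pair $(y,z)$ determines $\mathfrak a$, and hence the class.

If $z=0$, then $\mathfrak a$ is fixed by $\Gal(L/K)$. Its class is that of $\mathfrak a^{-2}=(N_{L/K}\mathfrak a)^{-1}\OO_L$, and so comes from $\Cl(K)$. There are $O(1)$ such classes.

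Suppose that $z\ne0$. The element $y^2-dz^2$ generates the cube of an ideal of $K$. The elements of $K^*$ with this property form a finite group modulo cubes. Hence there is a non-zero $u\in\OO_K$, in a finite set depending only on $K$, such that
\[
u(y^2-dz^2)=x^3
\]
for some $x\in K$. Necessarily $x\in\OO_K$. Multiplying by $u^3$, we see that $(ux,u^2y)$ is an integral point on $E_k$, where $k=u^4dz^2$.

Let $S$ consist of the infinite places and the primes dividing $udz$. By (\ref{eq:d}) and (\ref{eq:z}), $M(S)\ll D^{5/4}$. For given $u$ and $z$, Cor.\ \ref{cor:points} therefore leaves $O(D^{5\theta/4+\epsilon})$ possibilities for $y$. By (\ref{eq:z}) there are $O(D^{1/4})$ possibilities for $z$.
\end{proof}

\begin{cor}\label{cor:cubic}
The number of cubic extensions of $K$ unramified outside $S$ is $O(M(S)^{\lambda+\epsilon})$. In particular, $K$ has $O((N\mathfrak D)^{\lambda+\epsilon})$ cubic extensions of relative discriminant $\mathfrak D$.
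\end{cor}
\begin{proof}
The Galois closure of such an extension is unramified outside $S$ and contains at most three cubic extensions of $K$. It is cyclic of degree $3$ over a field $L$ with $[L:K]\leq2$.

By Lemma \ref{lem:cohom}, applied to the trivial module $\Z/2\Z$, there are $O(C^{\#S})$ choices for $L$. Each has $\Delta_L\ll M(S)$, by (\ref{eq:landau}). By the same lemma, applied over $L$ to the trivial module $\Z/3\Z$, each $L$ has at most $C^{\#S}\#\Cl(L)[3]$ cyclic cubic extensions unramified outside $S$. Here $C$ depends only on $[K:\Q]$. Now use Theorem \ref{thm:class} and (\ref{eq:divisor}).
\end{proof}

\subsection{Elliptic curves of given conductor}
\begin{thm}\label{thm:conductor}
Let $K$ be a number field containing $\omega$. The number of $K$-isomorphism classes of elliptic curves over $K$ with good reduction outside $S$ is $O_{K,\epsilon}(M(S)^{\theta(K)+\epsilon})$. In particular, the number with conductor $\mathfrak N$ is
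\[
O_{K,\epsilon}\bigl((N\mathfrak N)^{\theta(K)+\epsilon}\bigr).
\]
Numerically, $\theta(K)=\frac{0.556\dots}{\log q(K)}$.
\end{thm}
\begin{proof}
We may assume that $S\supset S_0$, so that $\OO_{K,S}$ is a principal ideal domain in which $6$ is a unit. A curve with good reduction outside $S$ then has a Weierstrass equation over $\OO_{K,S}$ whose discriminant $\Delta$ is an $S$-unit \cite[Prop.\ VIII.8.7]{Si1}. The invariants $c_4,c_6\in\OO_{K,S}$ of this equation determine the curve, and satisfy
\[
c_6^2=c_4^3-1728\Delta.
\]
A change of variables multiplies $\Delta$ by the twelfth power of any $S$-unit. We may thus take $\Delta$ in a set of representatives for $\OO_{K,S}^*$ modulo twelfth powers, and this set has at most $12^{\#S}$ elements. For each $\Delta$, the pair $(c_4,c_6)$ lies in $E_{-1728\Delta}(K,S)$. The result follows from Cor.\ \ref{cor:points} and (\ref{eq:divisor}).
\end{proof}

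\section{Rational points on twists}\label{sec:rational}
\subsection{Curves of genus one}
Heath-Brown \cite{HB} showed that an irreducible plane cubic over $\Q$ has $O(B^{2/3+\epsilon})$ rational points of height at most $B$, uniformly in its coefficients. Ellenberg and Venkatesh \cite{EV1} lowered the exponent slightly for smooth cubics. For the curves $E_k$, the uniform exponent tends to zero as $q(K)$ grows.

Let $H_K$ be the multiplicative height on $\mathbb{P}^2(K)$ relative to $K$.

\begin{thm}\label{thm:rational}
Let $K$ be a number field containing $\omega$. For all $k\in K^*$ and $B\geq2$, the curve $Y^2Z=X^3+kZ^3$ has
\[
O_K\bigl(B^{240/\log q(K)}\bigr)
\]
points $P\in\mathbb{P}^2(K)$ with $H_K(P)\leq B$. The implied constant does not depend on $k$.
\end{thm}
\begin{proof}
On the curve we have $x^3/k=X^3/(Y^2Z-X^3)$. By (\ref{eq:height}), the points to be counted satisfy $\hat h_K(P)\leq h_0$, where $h_0=\frac12\log B+O(1)$.

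The curves with $M(k)$ below any given bound fall into finitely many isomorphism classes. For these the number of points is at most a power of $\log B$, up to a constant. We may therefore assume that $M(k)$ is large. By (\ref{eq:rankM}), the rank $r$ of $E_k(K)$ is then at most $2.01\log M(k)/\log q$.

Let $P\in E_k(K)$ have infinite order, and let $\pr$ be one of the primes counted in $M(k)$. The function $x^3/k$ is unchanged when $k$ is rescaled by a sixth power, so we may compute with a local model in which $1\leq v_\pr(k)\leq5$. This model is minimal. Its reduction type is $\mathrm{II}$, $\mathrm{IV}$, $\mathrm{I}_0^*$, $\mathrm{IV}^*$ or $\mathrm{II}^*$, and in each case the group of components is killed by $6$ \cite[Ch.\ IV, \S9]{Si2}. Thus $Q=6P$ has non-singular reduction. This forces $v_\pr(x(Q))\leq0$, and so $v_\pr(x(Q)^3/k)\leq-1$.

Summing over $\pr$ and using (\ref{eq:height}), we get
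\[
36\,\hat h_K(P)=\hat h_K(Q)\geq\tfrac16\log M(k)-O(1).
\]
Since $M(k)$ is large, $\hat h_K(P)\geq\mu$, where $\mu=\frac1{217}\log M(k)$.

If $h_0<\mu$, only torsion points are counted, and there are at most $q$ of them. Otherwise, consider the balls of radius $\sqrt\mu/2$ around the points of the Mordell--Weil lattice. Their interiors are disjoint, so comparing volumes shows that the number of points is at most
\[
q\,\bigl(1+2\sqrt{h_0/\mu}\bigr)^r\leq q\cdot3^{rh_0/\mu}\leq q\,\exp\left(\frac{480\,h_0}{\log q}\right).
\]
Here we used that $1+2\sqrt t\leq3^t$ for $t\geq1$, and that $217\cdot2.01\cdot\log3<480$.
\end{proof}

\subsection{Curves of higher genus}\label{subs:genus}
Complex multiplication is not needed for the gain of $\log n$.

\begin{prop}\label{prop:abelian}
Let $K$ be any number field, and let $n\geq2$. Let $A/K$ be an abelian variety of dimension $g$ with good reduction outside $S$. If $[K(A[n]):K]\leq m$, then
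\[
n^{\rank A(K)}\ll_{K,g,m,n,\epsilon}M(S)^{g(m-1)+\epsilon}.
\]
\end{prop}
\begin{proof}
Adjoin the primes dividing $n$ to $S$. Then $L=K(A[n])$ is unramified outside $S$, and $A(K)/nA(K)$ embeds in $H^1(K,A[n];S)$. By Lemma \ref{lem:cohom}, the latter group has order at most $C^{\#S}(\#\Cl(L))^{2g}$. Apply (\ref{eq:landau}) and (\ref{eq:divisor}).
\end{proof}

\begin{cor}
Let $C_0/K$ be a smooth projective curve of genus $g\geq2$ with $m$ automorphisms over $\overline K$. Suppose that the $n$-torsion of its Jacobian $J_0$ is rational over $K$, where $n\geq3$. Then every twist $C$ of $C_0$ with good reduction outside $S$ satisfies
\[
\#C(K)\ll_{K,C_0,n}M(S)^{2gm/\log n}.
\]
\end{cor}
\begin{proof}
The group $\Aut_{\overline K}(C_0)$ embeds in the automorphism group of the polarized Jacobian. Since $n\geq3$, it acts faithfully on $J_0[n]$ \cite[Prop.\ 17.5]{Mi}. As $G_K$ acts trivially on $J_0[n]$, every automorphism of $C_0$ is defined over $K$.

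The twist $C$ is therefore given by a homomorphism $\rho:G_K\to\Aut(C_0)$. If $J$ is the Jacobian of $C$, then $G_K$ acts on $J[n]$ through $\rho$. Hence $[K(J[n]):K]\leq m$.

Silverman \cite[Thm.\ 1]{Si3} proved that $\#C(K)\ll_{K,C_0}7^{\rank J(K)}$ for all twists $C$ of $C_0$. The result follows from Prop.\ \ref{prop:abelian}, because $\log7<2$.
\end{proof}

\begin{thebibliography}{BSTTTZ}
\bibitem[BEG]{BEG} A. B\'erczes, J.-H. Evertse and K. Gy\H{o}ry, Effective results for hyper- and superelliptic equations over number fields, {\em Publ. Math. Debrecen} {\bf 82} (2013), 727--756.
\bibitem[BSTTTZ]{B+} M. Bhargava, A. Shankar, T. Taniguchi, F. Thorne, J. Tsimerman and Y. Zhao, Bounds on $2$-torsion in class groups of number fields and integral points on elliptic curves, {\em J. Amer. Math. Soc.} {\bf 33} (2020), 1087--1099.
\bibitem[BS]{BS} A. Brumer and J. H. Silverman, The number of elliptic curves over $\Q$ with conductor $N$, {\em Manuscripta Math.} {\bf 91} (1996), 95--102.
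\bibitem[CK]{CK} S. Chan and P. Koymans, A new pointwise bound for $3$-torsion of class groups, arXiv:2505.00611.
\bibitem[EV1]{EV1} J. S. Ellenberg and A. Venkatesh, On uniform bounds for rational points on nonrational curves, {\em Int. Math. Res. Not.} (2005), no. 35, 2163--2181.
\bibitem[EV2]{EV2} J. S. Ellenberg and A. Venkatesh, Reflection principles and bounds for class group torsion, {\em Int. Math. Res. Not.} (2007), Art. ID rnm002.
\bibitem[HB]{HB} D. R. Heath-Brown, The density of rational points on curves and surfaces, {\em Ann. of Math.} {\bf 155} (2002), 553--595.
\bibitem[HV]{HV} H. A. Helfgott and A. Venkatesh, Integral points on elliptic curves and $3$-torsion in class groups, {\em J. Amer. Math. Soc.} {\bf 19} (2006), 527--550.
\bibitem[JOP]{JOP} K. Jeong, G. Oh and J. Park, Counting elliptic curves over $\Q$ by conductor, arXiv:2612.24983.
\bibitem[La]{La} S. Lang, {\em Cyclotomic fields I and II}, Springer, New York, 1990.
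\bibitem[Me]{Me} L. Merel, Bornes pour la torsion des courbes elliptiques sur les corps de nombres, {\em Invent. Math.} {\bf 124} (1996), 437--449.
\bibitem[Mi]{Mi} J. S. Milne, Abelian varieties, in {\em Arithmetic geometry} (G. Cornell and J. H. Silverman, eds.), Springer, New York, 1986, 103--150.
\bibitem[OAI]{OAI} OpenAI, Vojta's conjecture and strong Bombieri--Lang, preprint, December 2026.
\bibitem[OT]{OT} T. Ooe and J. Top, On the Mordell--Weil rank of an abelian variety over a number field, {\em J. Pure Appl. Algebra} {\bf 58} (1989), 261--265.
\bibitem[Pi]{Pi} L. B. Pierce, A bound for the $3$-part of class numbers of quadratic fields by means of the square sieve, {\em Forum Math.} {\bf 18} (2006), 677--698.
\bibitem[Sh]{Sh} T. Shioda, Some remarks on elliptic curves over function fields, {\em Ast\'erisque} {\bf 209} (1992), 99--114.
\bibitem[Si1]{Si1} J. H. Silverman, {\em The arithmetic of elliptic curves}, 2nd ed., Springer, 2009.
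\bibitem[Si2]{Si2} J. H. Silverman, {\em Advanced topics in the arithmetic of elliptic curves}, Springer, New York, 1994.
\bibitem[Si3]{Si3} J. H. Silverman, A uniform bound for rational points on twists of a given curve, {\em J. London Math. Soc.} (2) {\bf 47} (1993), 385--394.
\bibitem[ST]{ST} A. Shankar and J. Tsimerman, Non-trivial bounds on $2$, $3$, $4$, and $5$-torsion in class groups of number fields, conditional on standard $L$-function conjectures, arXiv:2112.12949.
\bibitem[Ts]{Ts} J. Tsimerman, Brauer--Siegel for arithmetic tori and lower bounds for Galois orbits of special points, {\em J. Amer. Math. Soc.} {\bf 25} (2012), 1091--1117.
\bibitem[Wo]{Wo} S. Wong, On the rank of ideal class groups, in {\em Number theory (Ottawa, 1996)}, CRM Proc. Lecture Notes {\bf 19}, Amer. Math. Soc., 1999, 377--383.
\end{thebibliography}
\end{document}
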